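\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\tG}{\widetilde{\mathcal G}}
\newcommand{\K}{\mathcal K}
\newcommand{\tK}{\widetilde{\mathcal K}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cp}{\operatorname{cap}}
\renewcommand{\phi}{\varphi}
\title{\normalsize\bf SPECTRAL DIMENSION AND CRITICAL EXPONENTS FOR\\ FREE FIELD PERCOLATION ON CABLE SYSTEMS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the excursion sets of the Gaussian free field on the cable system of a transient graph of bounded degree. We prove that the exponents governing cluster volumes, at and near criticality, depend on the graph only through its spectral dimension $d>2$. Namely, $\gamma=\frac4{d-2}\vee1$ and $\delta=\Delta=\frac{d+2}{d-2}\vee2$, and the estimates hold up to constants when $d\ne6$. Only on-diagonal heat kernel bounds are assumed, so the result covers every transient vertex-transitive graph. For graphs with volume growth $r^\alpha$ and Green function decay $r^{-\nu}$, we also show that the correlation length exponent is $\frac2\nu\vee\frac1{\alpha-\nu}$. Thus the values obtained or predicted by Drewitz, Pr\'evost and Rodriguez for $\nu\le1$ hold precisely when $3\nu\le2\alpha$.
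\end{abstract}

\section{Introduction}

On a Euclidean lattice, the critical exponents of a given model should depend on the dimension alone. A general graph has several inequivalent dimensions, and one would like to know which of them, if any, determines the universality class. The spectral dimension, which describes the return probability of the random walk, is a classical candidate in the physics literature, see \cite{BC}. The purpose of this article is to prove that it is the right one for percolation of the Gaussian free field on cable systems, both below and above the upper-critical dimension.

This model was introduced by Lupu \cite{Lu}. Drewitz, Pr\'evost and Rodriguez \cite{DPR} considered it on graphs with volume growth exponent $\alpha$ and Green function exponent $\nu$. For $\nu\le1$ they determined the correlation length and susceptibility exponents, predicted the remaining volume exponents by scaling, and proposed that the pair $(\alpha,\nu)$ labels the universality class.

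Much has been learnt since, above all at the critical point. The one-arm probability and the correlation length for $\nu\le\alpha/2$ were studied in \cite{DPRarm}. The critical volume exponent is known on $\mathbb Z^d$ and on low-dimensional graphs of the above type, see \cite{CD1,CD2,DPRvol}. One-arm estimates in higher dimensions, including the critical one, are obtained in \cite{RSZ,Gao}, and the scaling limit on $\mathbb Z^3$, $\mathbb Z^4$ and $\mathbb Z^5$ is constructed in \cite{CD3}. These works take place on the lattice or on graphs with a regular large-scale geometry. Our main theorem makes no reference to a metric, and its proof uses no one-arm estimate.

\medskip
Throughout, $\G=(G,\lambda)$ is an infinite connected graph of bounded degree, whose edge weights $\lambda_{x,y}$ are bounded away from $0$ and $\infty$. We set $\lambda_x=\sum_y\lambda_{x,y}$ and fix a vertex $0\in G$. The random walk $X$ jumps from $x$ to $y$ at rate $\lambda_{x,y}/\lambda_x$. Its heat kernel and Green function are
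\[
q_t(x,y)=P_x(X_t=y)/\lambda_y,\qquad g(x,y)=\int_0^\infty q_t(x,y)\,{\rm d}t .
\]
For a real number $d>2$ we consider the conditions
\begin{align}
q_t(x,x)&\le Ct^{-d/2}\quad\text{for all }x\in G,\ t\ge1,\tag{$U_d$}\label{U}\\
q_t(0,0)&\ge ct^{-d/2}\quad\text{for all }t\ge1.\tag{$L_d$}\label{L}
\end{align}
When both hold, $d$ is the spectral dimension of $\G$.

Let $\tG$ be the cable system, in which the edge $\{x,y\}$ is an interval of length $1/2\lambda_{x,y}$, and let $\phi$ be the Gaussian free field on $\tG$. Write $\tK^a$ for the component of $0$ in $\{\phi\ge a\}$, and $\K^a=\tK^a\cap G$. In discrete terms, $(\phi_x)_{x\in G}$ is centered Gaussian with covariance $g$, and $\K^a$ is the cluster of $0$ (empty if $\phi_0<a$) when, given this field, the edges are opened independently with probabilities
\begin{equation}\label{open}
1-\exp\{-2\lambda_{x,y}(\phi_x-a)_+(\phi_y-a)_+\}.
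\end{equation}
Under \eqref{U} the critical level is $a=0$.

\begin{The}\label{T1}
Let $d>2$. Assume \eqref{U}, and if $d<6$ assume also \eqref{L}. Set
\begin{equation}\label{delta}
\delta=\frac{d+2}{d-2}\vee2 .
\end{equation}
If $d\ne6$, then for all integers $k,n\ge1$ and $0<|a|\le1$,
\begin{align}
\E\big[|\K^a|^k1\{|\K^a|<\infty\}\big]&\asymp_k|a|^{1-k\delta},\label{moments}\\
\P(|\K^0|\ge n)&\asymp n^{-1/\delta}.\label{tail}
\end{align}
If $d=6$, the lower bounds are unchanged, and the upper bounds hold with the additional factors $\log^k(2/|a|)$ and $\log^{1/2}(2n)$, respectively.
\end{The}

Recall that the susceptibility exponent $\gamma$ and the gap exponent $\Delta$ are defined by requiring the left side of \eqref{moments} to be $|a|^{-\gamma-(k-1)\Delta+o(1)}$. By Theorem~\ref{T1} they exist, agree on the two sides of the critical point, and are given by
\begin{equation}\label{exps}
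\gamma=\delta-1=\frac4{d-2}\vee1,\qquad\Delta=\delta .
\end{equation}
Neither volume doubling nor a Harnack inequality is assumed. For instance, the theorem applies with $d=3$ to two copies of $\mathbb Z^3$ glued at a vertex, where $g(x,y)$ is not comparable to any function of the distance. It also settles the transitive case.

\begin{Cor}\label{C1}
Let $\G$ be a transient vertex-transitive graph with unit weights. If $\G$ has polynomial growth of degree $d\le5$, then $\gamma=\frac4{d-2}$ and $\delta=\Delta=\frac{d+2}{d-2}$. In all other cases, $\gamma=1$ and $\delta=\Delta=2$.
\end{Cor}

To speak of a correlation length one needs some geometry. We take the setting of \cite{DPR} for the graph distance $d_{\rm gr}$, that is
\begin{equation}\label{GV}
g(x,y)\asymp(1\vee d_{\rm gr}(x,y))^{-\nu},\qquad|B(x,r)|\asymp r^\alpha\qquad(x,y\in G,\ r\ge1).
\end{equation}
Here $\nu>0$, and $d_w=\alpha-\nu\ge2$ is the walk dimension. By \cite{GT}, as recalled in \cite[Section~1]{DPR}, \eqref{GV} implies that $q_t(x,x)\asymp t^{-\alpha/d_w}$ for $t\ge1$, and that
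\begin{equation}\label{HK}
q_t(x,y)\le Ct^{-\alpha/d_w}\exp\big\{-c\,(r^{d_w}/t)^{1/(d_w-1)}\big\}\quad\text{for }t\ge r=1\vee d_{\rm gr}(x,y).
\end{equation}
Hence Theorem~\ref{T1} applies with $d=2\alpha/d_w$, and $d\le6$ amounts to $3\nu\le2\alpha$. Let
\[
\tau_a(0,y)=\P(y\in\K^a,\ |\K^a|<\infty).
\]

\begin{The}\label{T2}
Assume \eqref{GV}, and set
\begin{equation}\label{xi}
\xi=|a|^{-\nu_c},\qquad\nu_c=\frac2\nu\vee\frac1{\alpha-\nu}.
\end{equation}
If $3\nu\neq2\alpha$, then for $0<|a|\le1$, $y\in G$ and $r=1\vee d_{\rm gr}(0,y)$,
\begin{align}
\tau_a(0,y)&\ge\tfrac12\tau_0(0,y)\quad\text{if }r\le c\xi,\label{twolow}\\
\tau_a(0,y)&\le C\tau_0(0,y)\exp\{-c(r/\xi)^c\}.\label{twoup}
\end{align}
If $3\nu=2\alpha$, the same holds after replacing $\xi$ by $\xi\log^{1/d_w}(2/|a|)$ in \eqref{twoup}.
\end{The}

Together with the known values of $\beta$ and $\eta$ (see \cite{DPR,Lu}), these theorems give the following table for all graphs satisfying \eqref{GV}.

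\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c||c|c|c|c|c|}\hline
&$\beta$&$\eta$&$\gamma$&$\delta=\Delta$&$\nu_c$\\\hline
$3\nu\le2\alpha$&$1$&$\nu-\alpha+2$&$\frac{2\alpha}\nu-2$&$\frac{2\alpha}\nu-1$&$\frac2\nu$\\\hline
$3\nu\ge2\alpha$&$1$&$\nu-\alpha+2$&$1$&$2$&$\frac1{\alpha-\nu}$\\\hline
\end{tabular}
\end{center}

The first row agrees with \cite[Table~1]{DPR}. The scaling relations $\gamma=\nu_c(2-\eta)=\beta(\delta-1)$ and $\Delta=\beta\delta$ hold in both rows. The hyperscaling relation $\alpha\nu_c=\gamma+2\beta$ holds if and only if $3\nu\le2\alpha$, and so does the Weinrib--Halperin prediction $\nu_c=2/\nu$.

Two limitations should be stated. We do not determine the logarithmic corrections at $d=6$. Moreover, the universality proved here is with respect to the graph. We do not prove that the excursion sets of the \emph{discrete} free field have these exponents, nor that their phase transition is continuous.

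\medskip
The proofs start from the fact that passing from level $0$ to level $a$ weights a finite cluster by $e^{-a^2\cp/2}$. This comes from \cite{DPR,DPRcap}, and is closely related to the exploration martingales of \cite{DW,LW}. The problem is then to compare volume with capacity.

By the variational principle, the mass of a cluster is at most its capacity times the average potential that it generates at its own points. We split this potential according to the time scales $t$ of the walk. Conditionally on the unbounded cluster, the finite clusters are those of a Dirichlet free field, and Wick's formula bounds the contribution of scale $t$ by $t^{(6-d)/4}$. This is where the number six enters. Using Gaussian moments to bound cluster masses is a familiar idea, see \cite{We}. What matters here is that our bound holds under the \emph{size-biased} law, so that it gives a closed inequality for the susceptibility. The correlation length is obtained from the time an independent walk needs to hit the unbounded cluster.

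Section~\ref{S2} collects the identities on which everything rests. Sections~\ref{S3} and~\ref{S4} prove the upper and lower bounds of Theorem~\ref{T1}. Section~\ref{S5} estimates the hitting time, and Section~\ref{S6} deduces Theorem~\ref{T2} and Corollary~\ref{C1}.

Condition \eqref{U} is in force from now on. The constants $c,C\in(0,\infty)$ may change from line to line. They depend only on the bounds on the degrees and weights, and on the exponents and constants in the hypotheses being used. Any further dependence is shown by a subscript.

\section{Cluster identities}\label{S2}

By \eqref{U} and the Cauchy--Schwarz inequality, $q_t(x,y)\le C(1+t)^{-d/2}$ for all $x,y$ and $t\geq 0$. In particular, $1/\lambda_x\le g(x,x)\le C$.

A \emph{domain} $U$ is either $\tG$ or a bounded open subset of $\tG$ with finite boundary. Under $\P_U$, the field $\phi$ is the free field vanishing outside $U$, with covariance $g_U$. For compact $K\subset U$, we write $e_K$ and $\cp_U(K)$ for the equilibrium measure and the capacity of $K$ relative to $U$. The probability that the diffusion on $\tG$ hits $K$ before leaving $U$ is $h_K=g_Ue_K$. We omit the subscript when $U=\tG$. For any nonzero measure $\mu$ on $K\cap G$,
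\begin{equation}\label{var}
\cp_U(K)\ge\cp(K)\ge\frac{\mu(G)^2}{\sum_{y,z}g(y,z)\mu(y)\mu(z)}.
\end{equation}
Since $g_U(x,y)/g_U(x,x)$ is the probability of hitting $x$ from $y$ before leaving $U$, we also have
\begin{equation}\label{gU}
g_U(x,y)/\sqrt{g_U(x,x)}\le Cg(x,y),\qquad x,y\in U\cap G.
\end{equation}

The \emph{sign clusters} of a function $\psi$ on $U$ are the closures of the components of $\{\psi\ne0\}$. We rely on three standard facts.
\begin{itemize}
\item[(M)] \emph{Strong Markov property} (see \cite[Section~2]{DPR}). Let $H$ be deterministic and continuous, and let $K$ be the union of the sign clusters of $\phi-H$ that meet a given finite set. Given $K$ and the field on $K$, the field $\phi$ on $U\setminus K$ is the harmonic extension of its boundary values plus an independent field of law $\P_{U\setminus K}$.
\item[(S)] Given $|\phi|$, the signs of the sign clusters of $\phi$ are independent and uniform \cite{Lu}. In particular, $\tau_0(0,y)\asymp g(0,y)$.
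\item[(F)] The sign cluster of $\phi$ at a vertex of $U$ is $\P_U$-a.s.\ a compact subset of $U$.
\end{itemize}
For bounded $U$, (F) holds because the zeros of $\phi$ accumulate at $\partial U$. For $U=\tG$, sign clusters have finite capacity by \cite[Remark~3.2]{DPR}. Moreover, \eqref{var} gives $\cp(A)^{-1}\le C(t/|A|+t^{1-d/2})$ for finite $A\subset G$ and $t\ge1$, so infinite sets have infinite capacity.

The following lemma is the mechanism behind \cite[Theorem~1.1]{DPR}. We give the proof because we need functionals of the field as well as of the cluster.

\begin{Lem}\label{Ltilt}
Let $S\subset U\cap G$ be finite, and let $\tK_S(\psi)$ be the union of the sign clusters of $\psi$ meeting $S$. If $F(\psi)\ge0$ depends only on $\tK_S(\psi)$ and on the values of $\psi$ there, then for all $a\in\mathbb R$,
\begin{equation}\label{tilt}
\E_U\big[F(\phi-a);\ \tK_S(\phi-a)\text{ is compact in }U\big]=\E_U\big[F(\phi)\,e^{-\frac{a^2}2\cp_U(\tK_S(\phi))}\big].
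\end{equation}
\end{Lem}

\begin{proof}
Let $B\subset U$ be a finite union of compact intervals, and let $M=\int\phi\,{\rm d}e_B$. The field $\phi-ah_B$ equals $\phi-a$ on $B$. By the Cameron--Martin formula, its law has density $\exp\{-aM-\frac{a^2}2\cp_U(B)\}$.

Suppose that $K=\tK_S(\phi)$ lies in the interior of $B$, and condition on $K$ and the field on it. The field vanishes on $\partial K$. By (M) and the sweeping identity, $M$ is therefore centered Gaussian with variance $\cp_U(B)-\cp_U(K)$. The conditional expectation of the density is thus $\exp\{-\frac{a^2}2\cp_U(K)\}$. Now let $B\uparrow U$ and use (F).
\end{proof}

Given $x\in U\cap G$, let $\tK$ be the sign cluster of $\phi$ at $x$ if $\phi_x>0$, and the empty set otherwise. Set $\K=\tK\cap G$ and
\[
w_a=e^{-\frac{a^2}2\cp_U(\tK)},\qquad\langle F\rangle=\E_U[(\phi_x)_+F].
\]
For $U=\tG$ and $x=0$, one has $\tK=\tK^0$ a.s. By \eqref{tilt}, on nonempty finite clusters the law of $\K^a$ is then that of $\K$ weighted by $w_a$. This law is even in $a$, so \emph{we assume from now on that $a>0$}. Another consequence of \eqref{tilt} is
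\begin{equation}\label{oneminus}
\langle1-w_a\rangle=\E_U[(\phi_x)_+-(\phi_x-a)_+]\le a/2 .
\end{equation}

The next lemma measures the effect of a small change of level on the two-point function. Define
\[
\kappa(x,y)=\min\Big\{\sqrt{g(x,y)},\ \sum_z g(x,z)\lambda_zg(z,y)\Big\},
\]
and note that $g\le C\kappa$.

\begin{Lem}\label{Ltwo}
Let $H$ be harmonic in $U$ with $0\le H\le a$, and constant if $U=\tG$. Let $x,y\in U\cap G$, and let $K$ be the sign cluster of $\phi-H$ at $x$. Then
\begin{equation}\label{two}
0\le\tfrac12g_U(x,y)-\E_U\big[(\phi_x-H_x)_+(\phi_y-H_y);\ y\in K\big]\le Ca\,\kappa(x,y).
\end{equation}
\end{Lem}

\begin{proof}
On the event $\{\phi_x>H_x\}$, property (M) shows that the conditional mean of $\phi_y$ is $(\phi_y-H_y)1\{y\in K\}+h^H_K(y)$. Here $h^H_K$ is the harmonic extension of $H|_K$ that vanishes outside $U$, so $0\le h_K^H\le ah_K$. Gaussian integration by parts gives $\E_U[(\phi_x-H_x)_+\phi_y]=g_U(x,y)\P_U(\phi_x>H_x)$. The middle expression in \eqref{two} therefore equals
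\begin{equation}\label{ident}
g_U(x,y)\,\P_U(0<\phi_x\le H_x)+\E_U\big[(\phi_x-H_x)_+h_K^H(y)\big].
\end{equation}
Both terms are nonnegative. The first is at most $Cag(x,y)$ by \eqref{gU}. Since $K\subset\tK$ on $\{\phi_x>H_x\}$, the second is at most $au$, where $u=\langle h_{\tK}(y)\rangle$. It remains to prove that $u\le C\kappa(x,y)$.

Apply the identity just obtained with $H$ equal to a constant $b>0$. The middle expression in \eqref{two} is at most $g(x,y)/2$. By \eqref{tilt}, the second term of \eqref{ident} equals $b\langle h_{\tK}(y)w_b\rangle$. Together with \eqref{oneminus}, this gives
\[
u\le\langle h_{\tK}(y)w_b\rangle+\langle1-w_b\rangle\le\frac{g(x,y)}{2b}+\frac b2 .
\]
The choice $b=\sqrt{g(x,y)}$ yields $u\le\sqrt{g(x,y)}$.

In order to hit $\tK$, the diffusion must visit a vertex within distance one of $\K$. Hence $h_{\tK}(y)\le C\sum_{z\in\K}g(z,y)$. By (S) and \eqref{gU},
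\[
\langle1\{z\in\K\}\rangle=\tfrac12\E_U[\phi_x\operatorname{sign}\phi_z]=\frac{g_U(x,z)}{\sqrt{2\pi g_U(z,z)}}\le Cg(x,z).
\]
Summing over $z$ gives the other bound on $u$.
\end{proof}

These identities involve factors of $\phi$. The last lemma of this section allows us to insert them. Its usefulness comes from the comparison
\begin{equation}\label{capcomp}
\cp(\K)\le\cp(\tK)\le C\cp(\K)\le C|\K|\qquad(U=\tG),
\end{equation}
which follows from the sweeping identity, because the diffusion started anywhere in $\tK$ hits $\K$ with probability at least $c$.

\begin{Lem}\label{Lweights}
Let $U=\tG$. For every finite $A\subset G$ and all $y_1,\dots,y_k\in A$, not necessarily distinct,
\[
\P(\K=A)\le C_k\,\E[\phi_{y_1}\cdots\phi_{y_k};\ \K=A].
\]
\end{Lem}

\begin{proof}
We may assume that $\P(\K=A)>0$. Fix $y\in A$ and $R\ge1$. Let $E$ be the event that $|\phi_z|\le R$ for all neighbors $z\notin A$ of $y$. By (M), $\P(E^{\mathsf c}\mid\K=A)\le C/R^2$.

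Now fix values $(\phi_z)_{z\in G\setminus\{y\}}$ that are positive on $A\setminus\{y\}$ and realize $E$. For $s>0$, let $W(s)$ be the conditional density of $\phi_y$ at $s$, multiplied by the conditional probability of $\{\K=A\}$ when $\phi_y=s$. By \eqref{open}, $W(s)$ is proportional to
\[
\exp\Big\{-\frac{\lambda_y}2s^2+s\sum_z\lambda_{y,z}\phi_z-2s\sum_{z\notin A}\lambda_{y,z}(\phi_z)_+\Big\}\,p(s).
\]
Here $p(s)$, the probability that the open edges inside $A$ connect $A$, is nondecreasing in $s$. Thus $W(s)\le e^{CR}W(s')$ whenever $0<s\le1\le s'\le2$. It follows that for $\varepsilon\le1$,
\[
\P(\phi_y\le\varepsilon\mid\K=A)\le C/R^2+\varepsilon e^{CR}.
\]
Choose $R$ and then $\varepsilon$ so that the right side is at most $1/2k$. With conditional probability at least $1/2$, all the $\phi_{y_i}$ then exceed $\varepsilon$.
\end{proof}

\section{Volume upper bounds}\label{S3}

We give the cluster $\K$ the measure $\mu(y)=\lambda_y\phi_y1\{y\in\K\}$, of total mass $m$. For $0<a\le1$, let
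\begin{equation}\label{V}
V=V(a)=\begin{cases}a^{-\delta},&d\ne6,\\ a^{-2}\log(2/a),&d=6.\end{cases}
\end{equation}

\begin{Prop}\label{Pup}
For $U=\tG$, $x\in G$, $k\ge1$ and $0<a\le1$, one has $\langle m^kw_a\rangle\le C_k\,aV^k$.
\end{Prop}

We will work in finite volume. Let $\Lambda\ni x$ be a finite subset of $G$, and let $U$ consist of $\Lambda$ and the open cables with an endpoint in $\Lambda$. By \eqref{tilt}, $\langle m^kw_a\rangle$ is a sum of nonnegative terms indexed by the possible values $A$ of the cluster at level $a$. Each term is a Gaussian integral over the field on $A$ and its neighbors, and converges as $\Lambda\uparrow G$. By Fatou's lemma, upper bounds that are uniform in $\Lambda$ therefore pass to $U=\tG$. The same applies to $\langle\phi_y1\{y\in\K\}w_a\rangle$.

Let $\psi=\phi+a$. Let $\cC$ be the union of $\tG\setminus U$ and of the sign clusters of $\psi$ that meet $\partial U$, and set $D=U\setminus\cC$. By (M), given $\cC$ and the field on it, $\psi|_D$ has law $\P_D$. Hence \eqref{tilt} gives
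\begin{equation}\label{anneal}
\E_U\big[\E_D[(\phi_x)_+F]\big]=\langle Fw_a\rangle
\end{equation}
for every functional $F\ge0$ of the cluster of $x$ and the field on it.

Let $I_0=[0,1]$ and $I_j=[2^{j-1},2^j]$ for $j\ge1$. Define
\[
g_j(y,z)=\int_{I_j}q_t(y,z)\,{\rm d}t,\qquad Y_j(y)=\sum_zg_j(y,z)\mu(z),\qquad\overline Y_j=\frac1m\sum_y\mu(y)Y_j(y).
\]
Finally, let $\chi=\langle mw_a\rangle\in(0,\infty)$, and let $\Q$ be the size-biased probability measure given by $\Q[F]=\langle Fmw_a\rangle/\chi$.

\begin{Lem}\label{Lwick}
For all $j\ge0$ and $k\ge1$, one has $\|\overline Y_j\|_{L^{2k}(\Q)}\le C_k\sigma_j$, where $\sigma_j=2^{j(6-d)/4}$.
\end{Lem}

\begin{proof}
Let $f_y(z)=\lambda_zg_j(y,z)$ and $\Phi_y=\sum_zf_y(z)\phi_z$. By reversibility, the semigroup property and \eqref{U},
\begin{equation}\label{fbounds}
\sum_zf_y(z)\le2^j,\qquad\sum_y\lambda_yf_y(z)\le2^j\lambda_z,\qquad\sup_{y'\in G}\sum_zg(y',z)f_y(z)\le C2^{j(2-d/2)}.
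\end{equation}
Fix $D$. The first and third bounds show that $v_y=\E_D[\Phi_y^2]\le C\sigma_j^2$. Wick's formula reads
\[
\E_D[\phi_x\phi_y\Phi_y^{2k}]=(2k-1)!!\,\Big(g_D(x,y)v_y^k+2k\,\E_D[\phi_x\Phi_y]\,\E_D[\phi_y\Phi_y]\,v_y^{k-1}\Big).
\]
By \eqref{fbounds},
\[
\E_D[\phi_y\Phi_y]\le C2^{j(2-d/2)},\qquad\sum_y\lambda_y\E_D[\phi_x\Phi_y]\le2^j\sum_z\lambda_zg_D(x,z).
\]
Consequently,
\begin{equation}\label{wick}
\sum_y\lambda_y\E_D[\phi_x\phi_y\Phi_y^{2k}]\le C_k\sigma_j^{2k}\sum_y\lambda_yg_D(x,y).
\end{equation}

Given $|\phi|$, the product $\phi_x\phi_y\Phi_y^{2k}$ is a polynomial with nonnegative coefficients in the signs of the clusters. By (S), every monomial has nonnegative mean. Keeping only the monomial that involves the cluster of $x$ alone, we find
\[
\E_D[\phi_x\phi_y\Phi_y^{2k}]\ge2\,\E_D\big[(\phi_x)_+\phi_y1\{y\in\K\}Y_j(y)^{2k}\big].
\]
For $k=0$ the same computation is an equality:
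\begin{equation}\label{gD}
g_D(x,y)=2\,\E_D\big[(\phi_x)_+\phi_y1\{y\in\K\}\big].
\end{equation}
Insert these two relations into \eqref{wick}, and average over $D$ using \eqref{anneal}. This gives
\[
\Big\langle w_a\sum_y\mu(y)Y_j(y)^{2k}\Big\rangle\le C_k\sigma_j^{2k}\chi .
\]
By Jensen's inequality, the left side is at least $\langle w_am\overline Y_j^{\,2k}\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pup}]
For every $J\ge0$, by \eqref{U},
\[
\sum_{y,z}g(y,z)\mu(y)\mu(z)\le m\sum_{j\le J}\overline Y_j+C_0\,m^22^{-J(d-2)/2}
\]
with a constant $C_0$. Combining this with \eqref{var}, we obtain
\begin{equation}\label{masscap}
m\le2\cp_U(\tK)\sum_{j\le J}\overline Y_j\qquad\text{whenever }2^{J(d-2)/2}\ge2C_0\cp_U(\tK).
\end{equation}

For $i\ge1$, let $J_i$ be the smallest $J\ge0$ such that $2^{J(d-2)/2}\ge2C_0ia^{-2}$. The sum $\sum_{j\le J_i}\sigma_j$ is at most a constant times
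\[
(ia^{-2})^{\frac{6-d}{2(d-2)}}\ \text{ if }d<6,\qquad\log(2ia^{-2})\ \text{ if }d=6,\qquad1\ \text{ if }d>6.
\]
In each case this is at most $Ci^ba^2V$ for some $b=b(d)>0$. By Lemma~\ref{Lwick} and Minkowski's inequality, the variable
\[
Z=\frac1{a^2V}\sum_{i\ge1}i^{-b-2}\sum_{j\le J_i}\overline Y_j
\]
therefore satisfies $\Q[Z^k]\le C_k$ for all $k$. Write $\zeta=a^2\cp_U(\tK)$, so that $w_a=e^{-\zeta/2}$. Applying \eqref{masscap} with $J=J_{\lceil\zeta\rceil}$ gives
\begin{equation}\label{key}
m\le2\zeta(1+\zeta)^{b+2}\,VZ .
\end{equation}

Choose a constant $C_1$ such that $\Q(Z\le C_1)\ge1/2$. By \eqref{key} and \eqref{oneminus},
\[
\chi\le2\big\langle mw_a1\{Z\le C_1\}\big\rangle\le CV\big\langle\zeta(1+\zeta)^{b+2}e^{-\zeta/2}\big\rangle\le CV\langle1-w_a\rangle\le CaV.
\]
Using \eqref{key} once more,
\[
\langle m^kw_{2a}\rangle=\chi\,\Q\big[m^{k-1}e^{-3\zeta/2}\big]\le C_k\,aV^k .
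\]
Replace $a$ by $a/2$ and let $\Lambda\uparrow G$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{T1}]
Take $U=\tG$ and $x=0$. By \eqref{capcomp} and Lemma~\ref{Lweights}, applied with $k+1$ points,
\begin{equation}\label{convert}
\E[|\K|^kw_a]\le\E\big[|\K|^ke^{-\frac{a^2}2\cp(\K)}\big]\le C_k\big\langle m^ke^{-\frac{a^2}2\cp(\K)}\big\rangle\le C_k\langle m^kw_{ca}\rangle .
\end{equation}
The left side is the moment in \eqref{moments}, and the right side is at most $C_kaV^k$ by Proposition~\ref{Pup}.

Next, \eqref{tilt} gives $\E[1-w_a;\K\ne\emptyset]=\P(0<\phi_0\le a)\le Ca$. Hence
\[
\P(|\K|\ge n)\le\E[1-w_a;\K\ne\emptyset]+n^{-1}\E[|\K|w_a]\le Ca(1+V/n).
\]
It remains to choose $a$ with $V(a)\asymp n$.
\end{proof}

\section{Connectivity and volume lower bounds}\label{S4}

In this section $U=\tG$ and $x=0$. We first show that the two-point function is stable under small changes of level.

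\begin{Prop}\label{Plow}
For all $a>0$ and $y\in G$,
\[
0\le\tau_0(0,y)-\tau_a(0,y)\le Ca\,\kappa(0,y).
\]
\end{Prop}

\begin{proof}
By \eqref{tilt}, the difference equals $\E[1-w_a;\,y\in\K]$. By \eqref{capcomp} and Lemma~\ref{Lweights}, with $a'$ a suitable constant multiple of $a$, this is at most
\[
\E\big[1-e^{-\frac{a'^2}2\cp(\K)};\,y\in\K\big]\le C\big\langle\phi_y1\{y\in\K\}(1-w_{a'})\big\rangle.
\]
By (S) and \eqref{tilt}, the last bracket is the middle expression of \eqref{two} for $H=a'$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{T1}]
Suppose first that $d\ge6$. By \cite[Theorem~1.1 and the proof of Corollary~1.3]{DPR}, on $\{\K^a\ne\emptyset\}$ the variable $\cp(\tK^a)$ has density
\[
\frac{e^{-a^2t/2}}{2\pi t\sqrt{g(0,0)t-1}},\qquad t>1/g(0,0),
\]
for every $a\ge0$. Since $|\K^a|\ge c\cp(\tK^a)$, both lower bounds follow, with $\delta=2$.

Now let $d<6$. We may assume that $a$ is small and $n$ is large. By \eqref{U} and \eqref{L}, for $t\ge1$,
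\[
\bar g_t:=\sum_y\lambda_yq_t(0,y)g(0,y)=\int_t^\infty q_s(0,0)\,{\rm d}s\asymp t^{1-d/2}.
\]
We average Proposition~\ref{Plow} against the probability measure $\lambda_yq_t(0,y)$. Using $\tau_0\asymp g$, $\kappa\le\sqrt g$ and Jensen's inequality, we get
\[
Ct^{-d/2}\,\E[|\K|w_a]\ge\sum_y\lambda_yq_t(0,y)\tau_a(0,y)\ge c\bar g_t-Ca\sqrt{\bar g_t}.
\]
If $t$ is a small constant multiple of $a^{-4/(d-2)}=aV$, the right side is at least $c\bar g_t/2$. Therefore $\E[|\K|w_a]\ge caV$.

By the upper bound in \eqref{tail}, clusters with $|\K|\le\varepsilon V$ contribute at most $C(\varepsilon V)^{1-1/\delta}=C\varepsilon^{1-1/\delta}aV$ to this expectation. Thus, for a small constant $\varepsilon$,
\[
\E\big[|\K|w_a;\ |\K|>\varepsilon V\big]\ge caV .
\]
This gives $\E[|\K|^kw_a]\ge c_kaV^k$ for all $k$. Finally, by the Cauchy--Schwarz inequality and the upper bound in \eqref{moments},
\[
\P(|\K|>\varepsilon V)\ge\frac{(caV)^2}{\E[|\K|^2w_a]}\ge ca .
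\]
Choosing $a$ so that $\varepsilon V=n$ completes the proof.
\end{proof}

\section{Hitting the unbounded cluster}\label{S5}

We return to the finite domain $U$ of Section~\ref{S3}, with $\psi=\phi+a$ and the set $\cC$, which plays the role of the unbounded cluster. Let $X$ be an independent random walk started at $x$, and let $T$ be the first time it visits a vertex of $\cC$. We write $\mathbf P$ for the joint law of the field and the walk, and set $t_a=aV(a)$. Only \eqref{U} is used in this section.

\begin{Prop}\label{Phit}
For all $0<a\le1$ and $s>0$, uniformly in $\Lambda$ and $x$,
\[
\mathbf P(T>st_a)\le C\exp\{-cs^{(d-2)/d}\}.
\]
\end{Prop}

\begin{proof}
Let $S\subset\Lambda$, $K=\tK_S(\psi)$ and $n\ge1$. Define
\[
E_S=\{S\cap\cC=\emptyset,\ \cp_U(K)\le na^{-2}\}.
\]
By \eqref{tilt},
\begin{equation}\label{bigcap}
\P_U(\{S\cap\cC=\emptyset\}\setminus E_S)\le e^{-n/2}.
\end{equation}
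Let $t=C_2n^{2/(d-2)}t_a$, where $C_2$ is a large constant. We claim that on $E_S$, given $K$, an independent walk started at any vertex visits $\cC$ by time $2t$ with probability at least $c$.

To prove this, condition on $K$ and on the field there. On $U'=U\setminus K$, the field $\psi$ is then the sum of $H=a(1-h_K)$ and a field of law $\P_{U'}$. We apply the second moment method to
\[
N=\int_t^{2t}\omega(X_s)\,{\rm d}s,\qquad\text{where }\omega(y)=\psi_y1\{y\in\cC\}.
\]

If we also condition on $\cC$ and the field there, $\psi|_{U'}$ has mean $\omega$ and covariance $g_{D'}$, where $D'=U'\setminus\cC$. Hence, for $y,z\in U'\cap G$,
\[
\E[\omega(y)]=H(y),\qquad\operatorname{Cov}(\omega(y),\omega(z))=g_{U'}(y,z)-\E[g_{D'}(y,z)].
\]
At all other vertices, $\omega=H$ is deterministic. Every point of $U'$ at which $\psi<0$ lies in $D'$. So by (S),
\[
\E[g_{D'}(y,z)]=2\,\E\big[\psi_y\psi_z;\ y,z\text{ lie in the same negative sign cluster of }\psi\big].
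\]
Since $-\psi$ is distributed as $\phi-H$ under $\P_{U'}$, Lemma~\ref{Ltwo} yields
\begin{equation}\label{cov}
\operatorname{Cov}(\omega(y),\omega(z))\le Ca\sqrt{g(y,z)}.
\end{equation}

For the first moment, note that $h_K\le ge_K$ and that $g(y,\cdot)$ is linear on each cable when $y\in G$. For $s\ge t$, the mean of $h_K(X_s)$ is therefore at most
\[
C\cp_U(K)\,s^{1-d/2}\le Cna^{-2}t^{1-d/2}.
\]
As $t_a\ge ca^{-4/(d-2)}$, this is at most $1/2$ when $C_2$ is large. Thus $N$ has mean at least $at/2$.

For the second moment, Jensen's inequality and \eqref{U} give $E_y[\sqrt{g(y,X_s)}]\le C(1+s)^{-(d-2)/4}$ for every $y\in G$. By \eqref{cov} and the Markov property of $X$, the second moment of $N$ is at most
\[
a^2t^2+Cat\int_0^t(1+s)^{-(d-2)/4}\,{\rm d}s .
\]
The integral is at most a constant times $t^{(6-d)/4}$, $\log(2+t)$ or $1$, according as $d<6$, $d=6$ or $d>6$. Since $t\ge t_a$, it is at most $Cat$ in each case. Hence $N>0$ with probability at least $c$, which proves the claim.

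Let $S_i$ be the range of $X$ up to time $2it$, and let $B_i$ be the event that $S_i\subset\Lambda$ and $E_{S_i}$ occurs. These events decrease in $i$. The claim, applied at time $2it$, gives $\mathbf P(B_{i+1})\le(1-c)\mathbf P(B_i)$. Together with \eqref{bigcap}, this shows that
\[
\mathbf P\big(T>2C_2n^{d/(d-2)}t_a\big)\le(1-c)^n+e^{-n/2}
\]
for every integer $n\ge1$. The proposition follows.
\end{proof}

\begin{Cor}\label{Ctwo}
For all $0<a\le1$, $y\in G$ and $t\ge t_a$,
\begin{equation}\label{split}
\tau_a(0,y)\le C\int_0^tq_s(0,y)\,{\rm d}s+Ct_a^{1-d/2}\exp\{-c(t/t_a)^{(d-2)/d}\}.
\end{equation}
\end{Cor}

\begin{proof}
Take $x=0$. The function $g_D$ is bounded by the Green function of $X$ killed on $\cC\cap G$. By \eqref{anneal} and \eqref{gD},
\[
2\big\langle\phi_y1\{y\in\K\}w_a\big\rangle=\E_U[g_D(0,y)]\le\frac1{\lambda_y}\int_0^\infty\mathbf P(X_s=y,\ T>s)\,{\rm d}s .
\]
For $s\le t$ we drop the condition on $T$. For $s>t$, the Markov property at time $s/2$ bounds the integrand by $Cs^{-d/2}\mathbf P(T>s/2)$, and we apply Proposition~\ref{Phit}. The bracket is thus bounded by the right side of \eqref{split}, uniformly in $\Lambda$, and hence also for $U=\tG$. Finally, arguing as in \eqref{convert}, $\tau_a(0,y)\le C\langle\phi_y1\{y\in\K\}w_{ca}\rangle$, and $t_{ca}\asymp t_a$.
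\end{proof}

\section{Denouement}\label{S6}

\begin{proof}[Proof of Theorem~\ref{T2}]
Recall that $d=2\alpha/d_w$ and $\tau_0(0,y)\asymp r^{-\nu}$.

We always have $\kappa(0,y)\le Cr^{-\nu/2}$. If $3\nu>2\alpha$, then $\alpha/2<\nu<\alpha$, and summing \eqref{GV} over dyadic annuli around $0$ and $y$ also gives $\kappa(0,y)\le Cr^{\alpha-2\nu}$. In both regimes, therefore,
\[
\kappa(0,y)\le Cr^{1/\nu_c}\,\tau_0(0,y).
\]
Proposition~\ref{Plow} now yields \eqref{twolow}.

For the upper bound, let $\ell=t_a^{1/d_w}$. This equals $\xi$ when $3\nu\ne2\alpha$, and $\xi\log^{1/d_w}(2/a)$ otherwise. Since $\tau_a\le\tau_0$, we may assume that $\rho=r/\ell\ge1$. We apply \eqref{split} with $t=(r\ell)^{d_w/2}$, so that
\[
t/t_a=r^{d_w}/t=\rho^{d_w/2}.
\]
As $t_a^{1-d/2}=\ell^{-\nu}=r^{-\nu}\rho^\nu$, the second term of \eqref{split} is at most $Cr^{-\nu}e^{-c\rho^c}$. By \eqref{HK}, the same bound holds for the part of the integral over $r\le s\le t$. For $s\le r$, the semigroup property and \eqref{HK} give
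\[
q_s(0,y)\le\frac{q_{s+r}(0,y)}{\lambda_yq_r(y,y)}\le Ce^{-cr}.
\]
These times contribute at most $Cre^{-cr}$, which is at most $Cr^{-\nu}e^{-c\rho}$ because $\ell\ge c$. This proves \eqref{twoup}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
By the theorems of Gromov, Trofimov and Varopoulos (see \cite[Sections~5 and~14]{Wo}), a transient vertex-transitive graph is of one of two types. Either it has polynomial growth of integer degree $d\ge3$, in which case $q_t(x,x)\asymp t^{-d/2}$ for $t\ge1$, or it satisfies \eqref{U} for every $d$. Theorem~\ref{T1} applies in both cases, and \eqref{exps} gives the stated values.
\end{proof}

\end{document}
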